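# Evaporation of Schwarzschild–de Sitter black holes to all orders in semiclassical gravity.

Claude

*Autonomous unpublished manuscript*

## 1. Introduction.

In this paper we let a quantum field act back on a four dimensional black hole. We follow the coupled system for the time, of order $\hbar^{-1}$, which the hole needs to radiate any prescribed fraction of its mass.

Dang's thesis [1] opens with the problem of bringing together quantum field theory and general relativity. It then treats the part of that problem in which the metric is prescribed, starting from the Hadamard two point function and the subtraction of its singularities. The next question is what the renormalized field does to the metric. This is governed by the semiclassical Einstein equation

$$Z(g,\omega):=G+\Lambda g-8\pi\varepsilon\,\langle T\rangle_\omega=0,\qquad \varepsilon=G_N\hbar, \tag{1.1}$$

whose main prediction is Hawking's [2]: black holes evaporate.

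The rigorous derivations of Hawking radiation keep the metric fixed, and the loss of mass is inferred afterwards from an energy balance. To obtain a theorem, one must control the state on the changing metric for a time during which the radiated modes are redshifted by a factor $e^{c/\varepsilon}$. One must also solve for that metric at the same time.

**The results.** We take $\Lambda>0$ and a Klein–Gordon field, for instance a massive minimally coupled one or a massless conformally coupled one. Let $M_{\rm in}$ be any mass below the Nariai bound and $M_{\rm fin}$ any smaller positive mass.

- *Existence* (Theorem 2.2). There are a metric and a Hadamard state, on a region containing both horizons, which solve (1.1) up to an error smaller than every power of $\varepsilon$. This holds uniformly during the whole time in which the mass falls from $M_{\rm in}$ to $M_{\rm fin}$. The mass obeys $\dot M=-\varepsilon F(M)+O(\varepsilon^2)$, where $F>0$ is Hawking's luminosity with its grey body factors.
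- *Uniqueness* (Theorem 2.3). Consider any family of solutions with spherically symmetric metrics, whose metrics and initial data keep bounded derivatives as $\varepsilon\to0$. After a short transient it agrees with the solution above to all orders, up to a time translation. No slow variation is assumed, and the initial state need not be a vacuum.

**The scope of the results.** We do not construct exact solutions: the error is $O(\varepsilon^\infty)$. Exact solutions of (1.1) are expected in general to contain runaway modes which grow on the Planck time scale [3]. For this reason the equation is usually read order by order in $\hbar$ [4, 5, 6]. Theorem 2.3 does apply to exact solutions, as long as their derivatives stay bounded. We do not treat $\Lambda=0$, rotation, or the Planckian end point.

**Relationship with other work.** On a fixed background, Hawking radiation was derived rigorously by Fredenhagen–Haag [7] and Bachelot [8], and for $\Lambda>0$ by Drouot [9]. The stationary state of Unruh [10], and its analogue with two horizons [11], were constructed and shown to be Hadamard in [12, 13, 14, 15]. The use of wave decay to compare other states with it appears in [14].

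The quasi-stationary picture of evaporation goes back to Bardeen [16]; see also Massar [17]. Meda, Pinamonti, Roncallo and Zanghì [18] derive a mass loss from the trace anomaly under an averaged energy condition. Del Río and Marañón-González [19] recently obtained a closed form evaporating Schwarzschild geometry from a reformulation of Hadamard renormalization; we do not use their approach. Existence theorems for (1.1) are known in cosmology [20, 21], and the linearization at Minkowski space is studied in [22]. To our knowledge, none of these works gives estimates for the coupled evolution of a state and a black hole which are uniform on the evaporation time scale.

We borrow several tools:

- the subtraction of singularities on a time slice, as in [6, 20];
- the redshift multiplier of Dafermos–Rodnianski [23];
- resonance expansions on stationary black holes [24, 25, 26];
- the continuation across a horizon of Damour–Ruffini [27];
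- the usual recursion of adiabatic theory, see for instance [28].

**The plan of the paper.** In Section 2 we subtract the Hadamard parametrix at equal times. This turns the quantum dynamics into a linear equation for a regular kernel, in which no large frequency appears. In Section 3 we show that waves on a slowly changing black hole decay, up to $O(\varepsilon^\infty)$. In Section 4 we deduce that the stress tensor has a short memory and an asymptotic expansion. Its leading flux is computed in Section 5. Sections 6 and 7 prove the two theorems.

## 2. Notation, definitions and the main theorems.

### 2.1. The field and the black hole.

The signature is $(-+++)$. The field equation is $Pu=0$, with

$$P=-\Box+V,\qquad V=m_\phi^2+\xi R,\qquad V_0:=m_\phi^2+4\xi\Lambda>0 .$$

We write $\omega$ for the two point function of a Hadamard state. The tensor $\langle T\rangle_\omega$ is defined by point splitting, with arbitrary but fixed renormalization constants. It is smooth and conserved [29, Theorem 2.1].

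For $0<M<1/(3\sqrt\Lambda)$, the function $\mu_M=1-2M/r-\Lambda r^2/3$ has two positive roots $r_b<r_c$. The surface gravities $\kappa=|\mu_M'|/2$ at these roots are

$$\kappa_b=\tfrac{\Lambda}{6}(r_c-r_b)\Big(2+\frac{r_c}{r_b}\Big)>\kappa_c=\tfrac{\Lambda}{6}(r_c-r_b)\Big(2+\frac{r_b}{r_c}\Big).$$

Between the roots, put $dx=dr/\mu_M$. Let $\mathsf t_\ell(\sigma)\neq0$ be the transmission coefficient at energy $\sigma^2$ of

$$-\partial_x^2+\mu_M\Big(\frac{\ell(\ell+1)}{r^2}+\frac{\mu_M'}{r}+V_0\Big). \tag{2.1}$$

Hawking's luminosity is

$$F(M)=\sum_{\ell\ge0}\frac{2\ell+1}{2\pi}\int_0^\infty\sigma\,|\mathsf t_\ell(\sigma)|^2\Big(\frac1{e^{2\pi\sigma/\kappa_b}-1}-\frac1{e^{2\pi\sigma/\kappa_c}-1}\Big)d\sigma . \tag{2.2}$$

It is positive. We shall see that it is finite and smooth in $M$.

### 2.2. The metrics.

Fix $0<M_{\rm fin}<M_{\rm in}<1/(3\sqrt\Lambda)$, and a compact interval $J\subset(0,1/(3\sqrt\Lambda))$ containing both masses in its interior. Choose $0<r_1<r_2$ so that both horizons lie in $(r_1,r_2)$ for all $M\in J$, and put $\Sigma=[r_1,r_2]\times S^2$.

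Let $r_*=\Lambda^{-1/2}$. On a small interval around $r_*$ we have $\mu_M>0$ for all $M\in J$. Let $\chi(r)\in[-1,1]$ be smooth, equal to $-1$ on the left of this interval and to $+1$ on its right.

Given smooth functions $m(t,r)\in J$ and $\psi(t,r)$ with $\psi(t,r_*)=0$, we set

$$\mu=1-\frac{2m}{r}-\frac{\Lambda r^2}{3},\qquad \nu=\chi\Big(1-\frac\mu2\Big),\qquad \rho=\frac{1-\nu^2}{\mu},$$

$$g=-\mu e^{2\psi}dt^2-2\nu e^{\psi}dt\,dr+\rho\,dr^2+r^2d\Omega^2 . \tag{2.3}$$

The function $\rho$ is smooth and positive, since $\rho=1-\mu/4$ where $\chi^2=1$.

The form (2.3) is a choice of coordinates. Here $r$ is the area radius and $m$ is the Misner–Sharp mass. The level sets of $t$ are the integral curves of $\mu^{-1}(\nabla r+\nu K)$, where $K=e^{-\psi}\partial_t$ is the Kodama field. We have

$$g^{tt}=-\rho e^{-2\psi},\qquad g^{tr}=-\nu e^{-\psi},\qquad g^{rr}=\mu .$$

The radial null vector fields are

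$$L_\pm=\partial_t+c_\pm\partial_r,\qquad c_\pm=e^{\psi}(\nu\pm1)/\rho .$$

Both point out of $\Sigma$ at $r_1$ and at $r_2$. Thus the slab $\{t>t_0\}$ lies in the future domain of dependence of $\{t_0\}\times\Sigma$, and no boundary condition is needed.

For $m=M$ and $\psi=0$ we get the Schwarzschild–de Sitter metric $g_M$. Its static time is given by $dt_s=dt+\nu\,dr/\mu$. For this metric $c_+$ vanishes only at $r_b$, with slope $\kappa_b$, and $c_-$ vanishes only at $r_c$, with slope $\kappa_c$.

### 2.3. The regular part of the two point function.

Let $\Gamma$ be the signed squared geodesic distance. Let

$$H_n=u_0\,\Gamma^{-1}+v_n\log|\Gamma|$$

be the real part of the Hadamard parametrix, with the series $v_n$ truncated at order $\Gamma^n$; see [1, Chapter 5] and [29]. To define it near $\partial\Sigma$, we extend $m$ and $\psi$ in $r$ by a fixed linear extension operator. We multiply $H_n$ by a cutoff equal to $1$ near the diagonal of $\Sigma\times\Sigma$, and use it only near $t=t'$. The *regular part* of $\omega$ at time $t$ is the matrix of kernels on $\Sigma\times\Sigma$

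$$W(t)=\Big(\partial_t^a\partial_{t'}^b(\operatorname{Re}\omega-H_n)\big|_{t'=t}\Big)_{a,b=0,1}.$$

We write $Pu=0$ as $\partial_t\mathbf u=A(t)\mathbf u$ for $\mathbf u=(u,\partial_tu)$. We denote its propagator by $U(t,s)$, $t\ge s$, and put $\mathcal A=A\otimes1+1\otimes A$.

**Lemma 2.1.** *We have*

$$\partial_tW=\mathcal A(t)W+S(t),\qquad \langle T\rangle_\omega=D(t)W+C(t). \tag{2.4}$$

*Here $D$ is a differential operator of order two followed by restriction to the diagonal. The coefficients of $\mathcal A$ and $D$, and the tensor $C$, are smooth functions of a finite jet of $g$. The kernel $S(t)$ depends only on $g$ at times within $1$ of $t$.*

*Given $k$, take $n$ large, and let $g$ depend smoothly on some parameters. Then $S$ is of class $C^k$ in the parameters, the time and the two points, with bounds involving finitely many derivatives of $g$.*

*Proof —* Apply $P$ in either variable to the parametrix before it is cut off. By the transport equations and the symmetry of their solutions [30], the result is a smooth function plus a smooth multiple of $\Gamma^n\log|\Gamma|$. The terms in which a derivative falls on the cutoff are smooth near $t=t'$, because there the two points are distinct and spacelike separated.

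Now differentiate $W$ in $t$, and eliminate the second time derivatives by means of $P$. What remains is $S$, which is formed from the terms just described and their first time derivatives. The same elimination in the point splitting formula gives the second identity.

Finally $\Gamma$, $u_0$ and $v_n$ are found by solving finitely many differential equations along short geodesics. This gives the stated dependence on $g$. ■

**A convention on norms.** For Cauchy data and kernels, $\|\cdot\|_k$ is a norm of order $k$ in the space variables. For a tensor on space-time, $\|\cdot(t)\|_k$ also includes time derivatives.

Our estimates lose derivatives. An inequality between $\|\cdot\|_k$ and $\|\cdot\|_{k'}$ means that for each $k$ it holds for some $k'$ and all large $n$. With this convention we may pass freely between the norms of $C^k$, $H^k$ and $H^k\otimes H^k$. A bound for $U$ therefore gives one for $U\otimes U$.

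The symbol $O(\varepsilon^N)$ refers to all these norms, uniformly in time.

**Definition.** A family $(g_\varepsilon,\omega_\varepsilon)$ on time intervals $[0,t_\varepsilon]$, with $t_\varepsilon=O(\varepsilon^{-1})$, is *regular* if:

- $g_\varepsilon$ has the form (2.3) for $-1\le t\le t_\varepsilon+1$, and $m_\varepsilon$, $\psi_\varepsilon$ and each of their derivatives are bounded uniformly in $\varepsilon$;
- for each $k$ and all large $n$, $\|W_\varepsilon(0)\|_k$ is bounded uniformly in $\varepsilon$.

### 2.4. The main theorems.

Let $M(\tau)$ solve $M'=-F(M)$ with $M(0)=M_{\rm in}$. It reaches $M_{\rm fin}$ at the finite time

$$\tau_{\rm fin}=\int_{M_{\rm fin}}^{M_{\rm in}}\frac{dM}{F(M)} .$$

**Theorem 2.2.** *There is a regular family $(g_\varepsilon,\omega_\varepsilon)$ on $[0,\tau_{\rm fin}/\varepsilon]$, for which $m_\varepsilon$ and $\psi_\varepsilon$ are smooth functions of $(\varepsilon t,r,\varepsilon)$ down to $\varepsilon=0$, such that*

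$$Z(g_\varepsilon,\omega_\varepsilon)=O(\varepsilon^\infty),$$

$$m_\varepsilon=M(\varepsilon t)+O(\varepsilon),\qquad \psi_\varepsilon=O(\varepsilon),\qquad \partial_tm_\varepsilon=-\varepsilon F(M(\varepsilon t))+O(\varepsilon^2).$$

*Moreover $\langle T\rangle_{\omega_\varepsilon}$ differs by $O(\varepsilon)$ from the stress tensor of the stationary Hadamard state of $g_{M(\varepsilon t)}$.*

In particular, the apparent horizon of the hole has radius $r_b(M(\varepsilon t))+O(\varepsilon)$, and its area strictly decreases.

**Theorem 2.3.** *Let $(g'_\varepsilon,\omega'_\varepsilon)$ be a regular family on $[0,t_\varepsilon]$, with $m'_\varepsilon$ valued in a fixed compact subset of $(M_{\rm fin},M_{\rm in})$. Assume that $Z(g'_\varepsilon,\omega'_\varepsilon)$ vanishes, or more generally is $O(\varepsilon^\infty)$. Then there are numbers $s_\varepsilon$ such that, for $\varepsilon^{-1/2}\le t\le t_\varepsilon-\varepsilon^{-1/2}$,*

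$$g'_\varepsilon(t)-g_\varepsilon(t+s_\varepsilon)=O(\varepsilon^\infty),\qquad \langle T\rangle_{\omega'_\varepsilon}(t)-\langle T\rangle_{\omega_\varepsilon}(t+s_\varepsilon)=O(\varepsilon^\infty),$$

*where $(g_\varepsilon,\omega_\varepsilon)$ is the family of Theorem 2.2.*

Thus the corrections to Hawking's law are independent of the initial state, to all orders.

## 3. Waves on a slowly changing black hole.

### 3.1. The stationary case.

We write $A_M$ for the generator associated with $g_M$.

**Proposition 3.1.** *There is $\gamma>0$ such that*

$$\|e^{tA_M}\mathbf u\|_k\le Ce^{-\gamma t}\|\mathbf u\|_{k'}\qquad(t\ge0,\ M\in J).$$

*Proof —* We use the resonance expansion for Klein–Gordon operators on Schwarzschild–de Sitter space [24, 25]. A resonance is a number $\sigma$ for which there is a nonzero solution $e^{-i\sigma t}w$, with $w$ smooth on $\Sigma$. The theorem states that, for some $\gamma_0>0$, there are finitely many resonances in $\operatorname{Im}\sigma>-\gamma_0$. Every solution is the sum of their contributions and of a remainder which obeys the stated estimate, with any rate below $\gamma_0$.

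The estimates behind this expansion are locally uniform in $M$, and the absence of resonances in $\operatorname{Im}\sigma\ge0$ is an open condition; see [24, §2.7] and [26, §5.1]. Since $J$ is compact, it suffices to exclude resonances with $\operatorname{Im}\sigma\ge0$.

We may assume that $w$ is a radial function times a spherical harmonic. Between the horizons, write the solution as $e^{-i\sigma t_s}\varphi(x)/r$ times this harmonic. Then $\varphi$ is a generalized eigenfunction of (2.1), with eigenvalue $\sigma^2$. It is asymptotic to multiples of $e^{\pm i\sigma x}$ as $x\to\pm\infty$. There are three cases.

- If $\operatorname{Im}\sigma>0$, then $\varphi\in L^2$. The operator (2.1) is nonnegative because $V_0>0$, so $\varphi=0$.
- If $\sigma$ is real and nonzero, constancy of the Wronskian of $\varphi$ and $\bar\varphi$ forces both asymptotic coefficients to vanish. So $\varphi=0$.
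- If $\sigma=0$, multiply the equation by $\bar w$ and integrate between the horizons. Again $\varphi=0$.

Thus $w$ vanishes to infinite order at the horizons. These are regular singular points of the radial equation, so $w=0$. ■

### 3.2. Boundedness on the evaporation time scale.

Because of its loss of derivatives, Proposition 3.1 cannot be perturbed directly. We first need a bound which tolerates a change of the metric of order one, spread over a time $\varepsilon^{-1}$.

We say that $g$ is *$B$-slow* on a time interval if the functions

$$m-m(t,r_*),\qquad \psi,\qquad \partial_tm$$

have $C^4$ norm at most $B\varepsilon$ there. In this section the metrics belong to a regular family, and they are $B$-slow on an interval of length $O(\varepsilon^{-1})$ containing $s\le t$. We take $\varepsilon$ small, depending on $B$ and on the order of the estimate.

At each time, $g$ is then within $O(B\varepsilon)$ of the *frozen* metric $g_{m(t,r_*)}$, with its first derivatives. Likewise $V=V_0+O(B\varepsilon)$.

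**Proposition 3.2.** *We have $\|U(t,s)\mathbf u\|_k\le C_B\|\mathbf u\|_{k'}$.*

*Proof —* Let $u$ be a real solution. Put

$$e=(\partial_tu)^2+|\nabla_\Sigma u|^2+u^2,\qquad E=\int_\Sigma e,\qquad Q=du\otimes du-\tfrac12g\big(g^{-1}(du,du)+Vu^2\big).$$

For a vector field $X$ we have

$$\nabla^a(Q_{ab}X^b)=Q_{ab}\nabla^aX^b-\tfrac12X(V)u^2 .$$

The last term is $O(B\varepsilon)e$. If $X$ is future timelike, its energy density is positive, and so is its flux through a spacelike future boundary.

*Step 1: the redshift.* Let $X_0=-\nabla t$ and $X=e^{h(r)}X_0$, where $h'=-\lambda\chi$. For a frozen metric,

$$e^{-h}Q_{ab}\nabla^aX^b=Q_{ab}\nabla^aX_0^b+\lambda\,Q(-\chi\nabla r,X_0).$$

Where $\mu<0$, the vector $-\chi\nabla r$ is future timelike. So the coefficient of $\lambda$ is positive definite in $(u,du)$.

Where $\mu=0$, this coefficient is nonnegative. It vanishes only if $u=0$ and $du$ is proportional to $dr$. In that case the first term equals

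$$(\partial_ru)^2\,\nabla^ar\,\nabla^br\,\nabla_aX_{0b}=-\tfrac12X_0(\mu)(\partial_ru)^2=\kappa\,(\partial_ru)^2 ,$$

since $\nabla r$ is proportional to $\partial_t$ and $X_0(r)=\chi$ on the horizons.

By compactness we can fix $\lambda$ large, and then $\delta>0$ small, so that $Q_{ab}\nabla^aX^b\ge c\,e$ on $\{\mu\le\delta\}$ for all $M\in J$. This inequality persists for a $B$-slow metric. The energy $E_X$ of $X$ is comparable to $E$, and therefore

$$\frac{d}{dt}E_X+cE_X\le C\int_{\{\mu\ge\delta\}}e . \tag{3.1}$$

*Step 2: the almost conserved energy.* Consider the moving region $\{\mu\ge-b\varepsilon\}$. Its two boundaries move with speed $O(B\varepsilon)$. On them, both null speeds $c_\pm$ point outwards and have modulus at least $cb\varepsilon$. So for $b$ large compared with $B$, they are spacelike future boundaries.

Let $\tilde X=\partial_t+a\varepsilon X$. Then

$$g(\tilde X,\tilde X)=-\mu e^{2\psi}-2a\varepsilon e^h+O(a^2\varepsilon^2).$$

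For $a$ large compared with $b$, the field $\tilde X$ is future timelike in the region. Its deformation tensor is $O_B(\varepsilon)$. Its energy $\tilde E$ on the region therefore satisfies

$$c\int_{\{\mu\ge\delta\}}e\le\tilde E\le CE,\qquad \frac d{dt}\tilde E\le C_B\,\varepsilon E .$$

Together with (3.1), this gives

$$E(t)\le CE(s)+C_B\,\varepsilon\int_s^tE .$$

Since $\varepsilon(t-s)$ is bounded, Gronwall's lemma gives $E(t)\le C_BE(s)$.

The spherical Laplacian $\Delta_{S^2}$ commutes with $P$. So the same bound holds for all $\Delta_{S^2}^pu$.

*Step 3: derivatives in $t$ and $r$.* Let $j\ge1$. Suppose that the derivatives in $(t,r)$ of order at most $j$ of all the $\Delta_{S^2}^pu$ are bounded in $L^2(\Sigma)$ by norms of the data. Write the equation as

$$L_+L_-u=\alpha L_-u+\beta L_+u+(\zeta_1\Delta_{S^2}+\zeta_2)u .$$

For a frozen metric, at $r=r_b$, we have $\rho=1$, $L_+=\partial_t$ and $L_-=\partial_t-2\partial_r$. The coefficient of $\partial_ru$ in $\Box u$ is $\mu'=2\kappa_b$ there. Hence $\alpha(r_b)=-\kappa_b$.

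Put $w=\partial_r^jL_-u-\beta\,\partial_r^ju$. Applying $\partial_r^j$ to the equation gives

$$L_+w+(j\,\partial_rc_+-\alpha)\,w=f .$$

Here $f$ involves only derivatives in $(t,r)$ of order at most $j$ of $u$ and $\Delta_{S^2}u$. It is therefore bounded.

Multiply by $e^{2p}w$, where $p=-\lambda(r-r_b)^2$ and $r_b=r_b(m(t,r_*))$, and integrate over $\Sigma$. The boundary terms have the good sign, and we obtain

$$\frac12\frac d{dt}\int e^{2p}w^2+\int e^{2p}\Big[(j-\tfrac12)\partial_rc_+-\alpha-L_+p\Big]w^2\le\int e^{2p}fw .$$

At $r_b$ the bracket equals $(j+\frac12)\kappa_b$, up to $O_B(\varepsilon)$. Elsewhere $-L_+p\ge c\lambda(r-r_b)^2-O_B(\lambda\varepsilon)$. So the bracket is bounded below by a positive constant when $\lambda$ is large. Hence $w$ stays bounded.

Exchanging $L_+$ with $L_-$, and $r_b$ with $r_c$, bounds $\partial_r^jL_+u$ in the same way. We thus control $\partial_r^{j+1}u$ and $\partial_r^j\partial_tu$. The equation gives the remaining derivatives of order $j+1$. The argument applies to each $\Delta^p_{S^2}u$, which completes the induction. ■

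### 3.3. Decay to all orders.

**Proposition 3.3.** *For every $N$,*

$$\|U(t,s)\mathbf u\|_k\le\big(Ce^{-\gamma(t-s)}+\varepsilon^N\big)\|\mathbf u\|_{k'}, \tag{3.2}$$

*where $C$ does not depend on $B$.*

*Proof —* Let $M=m(s,r_*)$. The coefficients of $A(s')-A_M$ are $O(B\varepsilon(1+s'-s))$ in $C^0$, and they are bounded in $C^\infty$. By interpolation they are $O_B(\varepsilon^{1/2}(1+s'-s))$ in each $C^k$. Now

$$U(t,s)-e^{(t-s)A_M}=\int_s^tU(t,s')\,(A(s')-A_M)\,e^{(s'-s)A_M}\,ds' .$$

By Propositions 3.1 and 3.2, this is $O_B(\varepsilon^{1/2})$, with a finite loss of derivatives. So (3.2) holds with $\varepsilon^{1/3}$ in place of $\varepsilon^N$.

Divide $[s,t]$ into $q=3N+1$ equal parts and compose the estimates. The resulting constant is

$$\big(Ce^{-\gamma(t-s)/q}+\varepsilon^{1/3}\big)^q\le(2C)^qe^{-\gamma(t-s)}+2^q\varepsilon^{q/3}.$$

The last term is at most $\varepsilon^N$ for small $\varepsilon$. ■

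## 4. The stress tensor of a slowly changing black hole.

By (2.4) and uniqueness for the wave equation,

$$W(t)=\mathcal U(t,s)W(s)+\int_s^t\mathcal U(t,s')S(s')\,ds',\qquad \mathcal U=U\otimes U . \tag{4.1}$$

We put $\theta=(\log\varepsilon)^2$, so that $e^{-\gamma\theta}=O(\varepsilon^\infty)$.

### 4.1. The memory of the state is short.

**Proposition 4.1.** *Let $(g,\omega)$ be a regular family which is $B$-slow on $[0,t]$. For small $\varepsilon$,*

$$\|W(t)\|_k+\|\langle T\rangle(t)\|_k\le C_k ,$$

*with $C_k$ independent of $B$.*

*If $(g',\omega')$ is a second such family and $t\ge\theta$, then for every $N$*

$$\|(\langle T\rangle'-\langle T\rangle)(t)\|_k\le C\sup_{|s-t|\le\theta+1}\|(g'-g)(s)\|_{k'}+C\varepsilon^N . \tag{4.2}$$

*Proof —* The source $S$ is bounded by Lemma 2.1. The first claim follows from (4.1) and (3.2), since $t=O(\varepsilon^{-1})$. Time derivatives of $W$ are expressed through (2.4).

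For the second claim, we have

$$\partial_t(W'-W)=\mathcal A'(W'-W)+(\mathcal A'-\mathcal A)W+(S'-S).$$

Apply Lemma 2.1 to the segment joining $(m,\psi)$ to $(m',\psi')$. It bounds the last two terms by the supremum in (4.2).

Now use Duhamel's formula from time $t-\theta$. The initial term is $O(\varepsilon^N)$, because $W$ and $W'$ are bounded. The integral of the factor in (3.2) is bounded. This proves (4.2) for $W'-W$, and then for the stress tensors by (2.4). ■

### 4.2. The stationary state.

For $g_M$, the source $S_M$ does not depend on time. Define

$$\mathcal R_M=\int_0^\infty e^{s\mathcal A_M}ds,\qquad W_M=\mathcal R_MS_M .$$

Then $\mathcal A_M\mathcal R_M=-1$, so $W_M$ is a stationary solution of (2.4). The operator $\mathcal R_M$ is smooth in $M$, with a finite loss for each derivative. This follows from Duhamel's formula for $\partial_Me^{s\mathcal A_M}$ and from Proposition 3.1.

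**Proposition 4.2.** *The kernel $W_M$ is the regular part of a Hadamard state $\omega_M$ of $g_M$, invariant under time translations and rotations. Its stress tensor $\langle T\rangle_M$ is smooth in $M$.*

*Proof —* Take any Hadamard state on a slightly larger slab; one exists by [31]. By (4.1) and Proposition 3.1, its regular part converges to $W_M$ as $t\to\infty$. So its time translates converge, on every slab, to a stationary two point function $\omega_M$.

Positivity and the commutator pass to the limit. Since $W_M$ is of class $C^k$ for $n$ large, whatever $k$, the limit is Hadamard. It does not depend on the initial choice, so it is rotation invariant. Smoothness in $M$ follows from (2.4). ■

The same construction on a larger interval in $r$ extends $\omega_M$ beyond $\partial\Sigma$.

### 4.3. The adiabatic expansion.

We call a family of metrics *adiabatic* if $m$ and $\psi$ are smooth functions of $(\tau,r,\varepsilon)$, where $\tau=\varepsilon t$, and if their Taylor series have the form

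$$m\sim m_0(\tau)+\sum_{j\ge1}\varepsilon^jm_j(\tau,r),\qquad \psi\sim\sum_{j\ge1}\varepsilon^j\psi_j(\tau,r).$$

On a compact interval in $\tau$, such a family is $B$-slow for some $B$.

**Proposition 4.3.** *Let a regular family have adiabatic metrics. At times at least $\theta$ after the initial one,*

$$\langle T\rangle=\sum_{j<N}\varepsilon^jT_j(\varepsilon t,r)+O(\varepsilon^N)\qquad\text{for every }N .$$

*The tensors $T_j$ are smooth, spherically symmetric and independent of the states. Moreover:*

1. *$T_0=\langle T\rangle_{m_0(\tau)}$.*
2. *$T_j(\tau)$ depends only on the germs at $\tau$ of the $m_i$ and $\psi_i$ with $i\le j$.*
3. *For $j\ge1$, adding a function $b(\tau)$ to $m_j$ adds $b(\tau)\,\partial_M\langle T\rangle_M|_{M=m_0(\tau)}$ to $T_j$.*

*Proof —* Near the time $\tau/\varepsilon$, and as a function of a local time $s$, the metric is given by $(m,\psi)(\tau+\varepsilon s,r,\varepsilon)$. This is smooth in $(\tau,\varepsilon)$, down to $\varepsilon=0$. By Lemma 2.1, the objects $\mathcal A,S,D,C$ therefore have Taylor expansions in $\varepsilon$, to any given order if $n$ is large.

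Define $W_0=W_{m_0(\tau)}$ and

$$W_j=\mathcal R_{m_0(\tau)}\Big(S_j+\sum_{i=1}^j\mathcal A_iW_{j-i}-\partial_\tau W_{j-1}\Big). \tag{4.3}$$

Then $\sum_{j<N}\varepsilon^jW_j(\varepsilon t)$ solves the first equation of (2.4) up to $O(\varepsilon^N)$. Its difference from $W$ is bounded at the initial time. By (3.2), this difference is $O(\varepsilon^N)$ after a time $\theta$. Inserting this in the second equation of (2.4) gives the expansion.

The coefficients of an asymptot expansion are unique. So the $T_j$ do not depend on $n$, and they are smooth. By (4.3) they do not depend on the state either, so they are rotation invariant.

Properties 1 and 2 are read from (4.3). For property 3, note that $m_j$ enters at order $\varepsilon^j$ without any $\tau$-derivative, since each such derivative carries a further factor $\varepsilon$. Adding $b(\tau)$ to $m_j$ thus adds $b\,\partial_M\mathcal A_M$, $b\,\partial_MS_M$, $b\,\partial_MD_M$ and $b\,\partial_MC_M$ to the coefficients of order $j$. Differentiating $\mathcal A_MW_M+S_M=0$ in $M$ shows that it adds $b\,\partial_MW_M$ to $W_j$. Property 3 follows. ■

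## 5. The flux of the stationary state.

In this section the metric is $g_M$. We identify the energy flux of $\omega_M$ by the argument of [27], with the Hadamard condition in place of the choice of an analytic continuation.

### 5.1. The behaviour at the horizons.

Let $Y$ be a real spherical harmonic. Let $f$ be a real test function of the form $f(t,r)Y$, supported between the horizons. The functions

$$u_+=\omega_M(\cdot,f),\qquad u_-=\omega_M(f,\cdot)$$

are smooth solutions, and are multiples of $Y$. We put $\hat u_\pm(\sigma,r)=\int e^{i\sigma t}u_\pm\,dt$. Near a horizon we write $y=r-r_b$ or $y=r_c-r$, and $\kappa$ for its surface gravity.

**Lemma 5.1.** *The $\hat u_\pm$ are distributions in $r$, continuous in $\sigma\in\mathbb R$. For $\sigma\ne0$, near each horizon,*

$$\hat u_\pm=a_\pm\,(y\pm i0)^{i\sigma/\kappa}\,b(y)+\text{a smooth function},\qquad a_+=e^{2\pi\sigma/\kappa}a_- ,$$

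*where $b$ is smooth and $b(0)=1$.*

*Proof —* Let $h$ be a test function supported in a fixed compact set, and let $h_s$ be its time translate. We claim that

$$|\omega_M(h_s,f)|+|\omega_M(f,h_s)|\le Ce^{-\gamma|s|}\|h\|_{C^k} \tag{5.1}$$

for some $k$. For $s\ge0$, apply Proposition 3.1 to $u_\pm$. For $s\le0$, use stationarity to translate $f$ instead of $h$, and apply it to the smooth solutions $\omega_M(h,\cdot)$ and $\omega_M(\cdot,h)$. The first assertion of the lemma follows.

The $\hat u_\pm$ solve the radial equation. Its leading part at a horizon is $2\kappa y\,\partial_y^2+2(\kappa-i\sigma)\partial_y$, with exponents $0$ and $i\sigma/\kappa$. Its distributional solutions near $y=0$ are therefore spanned by a smooth solution and by $(y+i0)^{i\sigma/\kappa}b$ and $(y-i0)^{i\sigma/\kappa}b$.

Now take $h=e^{i\sigma t}\vartheta(t)\vartheta_1(y)e^{-i\eta y}Y$. Here the integer translates of $\vartheta$ form a partition of unity, and $\vartheta_1$ is a cutoff near $y=0$. By positivity and stationarity,

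$$|\omega_M(h_s,f)|^2\le\omega_M(h,\bar h)\,\omega_M(f,f).$$

On either horizon, $\nabla y$ is future null. The microlocal form of the Hadamard condition [32] then shows that $\omega_M(h,\bar h)$ decreases rapidly as $\eta\to-\infty$.

Take the geometric mean of this bound and (5.1), and sum over integers $s$. We find that the Fourier transform in $y$ of $\vartheta_1\hat u_+$ decreases rapidly as $\eta\to-\infty$. This excludes $(y-i0)^{i\sigma/\kappa}$ from $\hat u_+$. In the same way, $(y+i0)^{i\sigma/\kappa}$ is excluded from $\hat u_-$.

Finally, $u_+-u_-$ is a constant multiple of the difference of the retarded and advanced solutions with source $f$. The retarded solution decays in all norms, so its Fourier transform is smooth. The advanced solution vanishes for $y<0$. So the singular parts of $\hat u_+$ and $\hat u_-$ cancel for $y<0$. This reads $a_+e^{-\pi\sigma/\kappa}=a_-e^{\pi\sigma/\kappa}$. ■

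### 5.2. The luminosity.

**Proposition 5.2.** *Between the horizons, $-4\pi r^2(\langle T\rangle_M)^r{}_t=F(M)$. In particular $F$ is finite and smooth.*

*Proof —* For real $\sigma\ne0$, let $\varphi_b$ and $\varphi_c$ be the scattering solutions of (2.1) with an incoming wave of amplitude one from the black hole horizon and from the cosmological horizon, respectively. Thus

- $\varphi_b\sim e^{i\sigma x}+\mathsf r\,e^{-i\sigma x}$ at $-\infty$, and $\varphi_b\sim\mathsf t_\ell e^{i\sigma x}$ at $+\infty$;
- $\varphi_c\sim e^{-i\sigma x}+\mathsf r'e^{i\sigma x}$ at $+\infty$, and $\varphi_c\sim\mathsf t_\ell e^{-i\sigma x}$ at $-\infty$.

In the coordinates $(t,r)$, each of them has a term $y^{i\sigma/\kappa}$ at its own horizon and is smooth at the other one.

Let $w_+(t_s-t_s',x,x')$ be the component of $rr'\omega_M$ on a normalized real harmonic of degree $\ell$. Let $w_-$ be obtained by exchanging the two points. The canonical commutation relation and the spectral theorem for (2.1) give

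$$\hat w_+-\hat w_-=\frac1{2\sigma}\Big(\varphi_b(x)\overline{\varphi_b(x')}+\varphi_c(x)\overline{\varphi_c(x')}\Big).$$

By Lemma 5.1, the coefficients of $\varphi_b(x)$ in $\hat w_+$ and in $\hat w_-$ have ratio $e^{2\pi\sigma/\kappa_b}$. Those of $\varphi_c(x)$ have ratio $e^{2\pi\sigma/\kappa_c}$. Hence

$$\frac{\hat w_++\hat w_-}{2}=\frac1{4\sigma}\Big(\coth\frac{\pi\sigma}{\kappa_b}\;\varphi_b(x)\overline{\varphi_b(x')}+\coth\frac{\pi\sigma}{\kappa_c}\;\varphi_c(x)\overline{\varphi_c(x')}\Big). \tag{5.2}$$

There is no additional term at $\sigma=0$, by the continuity in Lemma 5.1.

The component $T^r{}_t=T_{t_sx}$ is odd under the isometry $t_s\mapsto-t_s$, whereas the parametrix and the local terms of the point splitting formula are even. So this component is obtained by applying the classical expression to the odd part of $\operatorname{Re}\omega_M$. This odd part is smooth, and its harmonic expansion converges with all derivatives. It vanishes on the diagonal, so the terms containing $\xi$ do not contribute. We are left with $\partial_{t_s}\partial_{x'}$ applied to the odd part, on the diagonal.

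The Fourier transform of the odd part is $i$ times the imaginary part of (5.2). The Wronskians are

$$\operatorname{Im}(\varphi_b\,\partial_x\overline{\varphi_b})=-\sigma|\mathsf t_\ell|^2=-\operatorname{Im}(\varphi_c\,\partial_x\overline{\varphi_c}).$$

Therefore each harmonic contributes to $-\int_{S^2}r^2T_{t_sx}\,d\Omega$ the amount

$$\frac1{8\pi}\int_{\mathbb R}\sigma|\mathsf t_\ell|^2\Big(\coth\frac{\pi\sigma}{\kappa_b}-\coth\frac{\pi\sigma}{\kappa_c}\Big)d\sigma .$$

This integral converges absolutely. Summing over the harmonics gives (2.2). ■

## 6. The construction of the evaporating solution.

### 6.1. The reduced equations.

Put $\mathcal E=G+\Lambda g$. Let $a,b$ range over $t,r$, and let $\nabla$ and $\Box_2$ refer to the two dimensional part of (2.3). Then

$$\mathcal E_{ab}=-\frac2r\nabla_a\nabla_br+g_{ab}\Big(\frac2r\Box_2r+\frac{\mu-1}{r^2}+\Lambda\Big).$$

Using $\mu\rho+\nu^2=1$, we compute

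$$\Box_2r=\partial_r\mu+\mu\,\partial_r\psi-e^{-\psi}\partial_t\nu,$$

$$\nabla_r\nabla_rr=\tfrac12\rho\,\partial_r\mu-\nu^2\partial_r\psi-\tfrac12\nu e^{-\psi}\partial_t\rho .$$

Define the smooth function $q(r,m)=\nu\,\partial_m\rho-2\rho\,\partial_m\nu$. We then have

$$\mathcal E^t{}_t=-\frac{2\partial_rm}{r^2},\qquad \mathcal E^r{}_t=\frac{2\partial_tm}{r^2},\qquad \mathcal E_{rr}-\rho\,\mathcal E^t{}_t=\frac{2\partial_r\psi+e^{-\psi}q\,\partial_tm}{r}.$$

Writing $T$ for $\langle T\rangle$, the $(t,r)$ block of (1.1) is equivalent to

$$\partial_rm=-4\pi\varepsilon r^2\,T^t{}_t, \tag{6.1}$$

$$\partial_r\psi=4\pi\varepsilon r\,(T_{rr}-\rho\,T^t{}_t)-\tfrac12e^{-\psi}q\,\partial_tm, \tag{6.2}$$

$$\partial_tm=4\pi\varepsilon r^2\,T^r{}_t . \tag{6.3}$$

**Lemma 6.1.** *Consider a spherically symmetric regular family. Suppose that (6.1) and (6.2) hold up to $O(\varepsilon^\infty)$, and that so does (6.3) at $r=r_*$. Then $Z=O(\varepsilon^\infty)$.*

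*Proof —* By hypothesis $Z^t{}_t$ and $Z_{rr}$ are $O(\varepsilon^\infty)$. Together with $Z^r{}_t$, these components determine the $(t,r)$ block of $Z$.

The tensor $Z$ is conserved. The $t$ component of the conservation law is

$$\partial_a\big(r^2e^\psi Z^a{}_t\big)=\tfrac12r^2e^\psi Z^{ab}\partial_tg_{ab}.$$

This is a linear ordinary differential equation in $r$ for $Z^r{}_t$, with bounded coefficients. Its source and its value at $r_*$ are $O(\varepsilon^\infty)$. So the whole $(t,r)$ block is $O(\varepsilon^\infty)$.

The $r$ component of the conservation law expresses the angular part of $Z$ through this block and its first derivatives. ■

### 6.2. Proof of Theorem 2.2.

Choose $\delta>0$ so that $M(\tau)$ stays in the interior of $J$ for $-\delta\le\tau\le\tau_{\rm fin}+\delta$. On this interval we construct the Taylor series of an adiabatic metric.

We start from $m_0=M(\tau)$. By Propositions 4.3 and 5.2, equation (6.3) at $r_*$ holds at order $\varepsilon$, since it reads $M'=-F(M)$.

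Suppose that $m_i$ and $\psi_i$ are known for $i<j$. Since $\partial_t=\varepsilon\partial_\tau$, the right hand sides of (6.1) and (6.2) at order $\varepsilon^j$ involve only known coefficients, by property 2 of Proposition 4.3. We integrate in $r$ from $r_*$, with $\psi_j(\tau,r_*)=0$. This determines $\psi_j$. It also determines $m_j$, up to the function $b_j(\tau)=m_j(\tau,r_*)$.

By property 3 and Proposition 5.2, equation (6.3) at $r_*$ and at order $\varepsilon^{j+1}$ is

$$b_j'=-F'(M(\tau))\,b_j+f_j(\tau),$$

where $f_j$ is a known smooth function. This linear equation has a solution on the whole interval, and we take the one with $b_j(0)=0$. The induction is complete.

By Borel's lemma there are smooth functions $m(\tau,r,\varepsilon)$ and $\psi(\tau,r,\varepsilon)$ with these Taylor series, and with $\psi=0$ at $r_*$. Using a cutoff in $\tau$, we modify them for $\tau\le-\delta/2$, so that near $\tau=-\delta$ they equal $M(-\delta)$ and $0$. The family is still adiabatic.

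Near $\tau=-\delta$ we take the stationary state $\omega_{M(-\delta)}$, and we propagate it by the field equation. This gives a spherically symmetric Hadamard state $\omega_\varepsilon$. By Proposition 4.1 its regular part stays bounded, so the family is regular on $[0,\tau_{\rm fin}/\varepsilon]$.

Proposition 4.3 applies for $t\ge0$. By construction, the hypotheses of Lemma 6.1 hold there, so $Z=O(\varepsilon^\infty)$. The remaining assertions are the leading terms of the expansions. ■

## 7. The uniqueness of the evaporation law.

We now prove Theorem 2.3. The first step is to show that the equation itself forces the metric to vary slowly.

**Lemma 7.1.** *A regular family with $Z=O(\varepsilon^\infty)$ is $B$-slow on $[0,t_\varepsilon]$, for some $B$ and all small $\varepsilon$.*

*Proof —* Suppose that $\|T\|_4\le C$ on a time interval. Then (6.1)–(6.3), the normalization of $\psi$ and the regularity of the family show that the metric is $B_0$-slow there, with $B_0$ depending only on $C$ and on the family.

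Such a bound on $T$ holds on $[0,1]$, by (4.1) and the ordinary finite time energy estimate. By Proposition 4.1 it also holds on any interval $[0,t]$ on which the metric is $B$-slow, with $C$ independent of $B$ once $\varepsilon$ is small.

Fix $B_0$ corresponding to both constants, and take $B=2B_0$. If the metric is $B$-slow on $[0,t]$, it is then $B/2$-slow on $[0,t]$. By continuity in $t$, it is $B$-slow on the whole interval. ■

**Proof of Theorem 2.3.** By Lemma 7.1, Proposition 4.1 applies to both families. Let $t_1=\varepsilon^{-1/2}$. Choose $s_\varepsilon$ so that

$$m_\varepsilon(t_1+s_\varepsilon,r_*)=m'_\varepsilon(t_1,r_*),$$

and translate $(g_\varepsilon,\omega_\varepsilon)$ by $s_\varepsilon$. We work as long as the translated time stays in $[0,\tau_{\rm fin}/\varepsilon]$. Put

$$d(t)=(m'_\varepsilon-m_\varepsilon)(t,r_*),\qquad \Delta_k(t)=\|(g'_\varepsilon-g_\varepsilon)(t)\|_k+\|(T'-T)(t)\|_k .$$

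All the $\Delta_k$ are bounded.

Substitute (6.3) into (6.2). The right hand sides of (6.1)–(6.3) are then $\varepsilon$ times smooth functions of $(r,m,\psi,T)$, and both families satisfy these equations up to $O(\varepsilon^\infty)$. Subtracting, and integrating in $r$ from $r_*$, we get

$$\|(g'_\varepsilon-g_\varepsilon)(t)\|_k\le C|d(t)|+C\varepsilon\Delta_k(t)+O(\varepsilon^\infty), \tag{7.1}$$

$$|\dot d(t)|\le C\varepsilon\Delta_0(t)+O(\varepsilon^\infty). \tag{7.2}$$

Insert (7.1) in (4.2), and use (7.2) to replace $d(s)$ by $d(t)$ for $|s-t|\le\theta+1$. Since $\varepsilon\theta=o(\varepsilon^{1/2})$, we obtain

$$\Delta_k(t)\le C|d(t)|+\varepsilon^{1/2}\sup_{|s-t|\le\theta+1}\Delta_{k'}(s)+O(\varepsilon^N).$$

We iterate this inequality $2N$ times, again replacing $d(s)$ by $d(t)$ at each step. Each iteration loses finitely many derivatives and widens the time window by $\theta+1$. The total width is $o(\varepsilon^{-1/2})$, so the iteration is allowed for $t_1\le t\le t_\varepsilon-t_1$. The last $\Delta_{k'}$ which appears is bounded. Hence

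$$\Delta_k(t)\le C|d(t)|+C\varepsilon^N . \tag{7.3}$$

By (7.2), we now have $|\dot d|\le C\varepsilon|d|+C\varepsilon^{N+1}$, with $d(t_1)=0$. Since $t_\varepsilon=O(\varepsilon^{-1})$, Gronwall's lemma gives $|d|\le C\varepsilon^N$. Then (7.3) gives $\Delta_k\le C\varepsilon^N$.

Finally, $m'_\varepsilon$ stays in a compact subset of $(M_{\rm fin},M_{\rm in})$. The bound on $d$ therefore keeps the translated time at a distance of order $\varepsilon^{-1}$ from the ends of $[0,\tau_{\rm fin}/\varepsilon]$. So the comparison continues up to $t_\varepsilon-t_1$. As $k$ and $N$ are arbitrary, the theorem is proved. ■
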